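\documentclass[11pt]{amsart}
\usepackage[a4paper,hmargin=3cm,vmargin=3cm]{geometry}
\usepackage{amsfonts,amssymb,enumerate}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\CMI}{\mathsf{M}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{claim}[theorem]{Claim}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Complete embedded minimal surfaces in $\R^4$]{Every open Riemann surface is a complete embedded minimal surface in $\R^4$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every open Riemann surface $M$ admits a complete conformal minimal embedding into $\R^4$. The embedding can be chosen so that its first three coordinates already embed $M$ harmonically into $\R^3$. Both dimensions are the smallest possible.
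\end{abstract}

\keywords{Embedded minimal surfaces, Riemann surfaces, harmonic embeddings}
\subjclass[2020]{53A10, 53C42, 32H02, 30F15}

\maketitle

\section{Introduction}

Let $M$ be a connected open Riemann surface. An immersion $X=(X_j)_{j=1}^n:M\to\R^n$ is conformal and minimal when it is harmonic and $\sum_j(\partial X_j)^2=0$. We call it an \emph{embedding} if it is a homeomorphism onto its image. This paper determines the smallest $n$ for which every $M$ is the conformal structure of a complete embedded minimal surface in $\R^n$.

Approximation methods produce complete minimal surfaces in abundance, but at first they controlled neither the conformal structure nor the self-intersections. For instance, the compact complete null curves of Alarc\'on and L\'opez \cite{AL}, and the complex curves in $\C^2=\R^4$ derived from them, are injective on the boundary of a domain which cannot be prescribed, and may have double points inside it. Much has been achieved since. Every open Riemann surface is a properly immersed minimal surface in $\R^3$ \cite{AL2}, a properly embedded null curve in $\C^3$ \cite{AF2}, and a properly embedded minimal surface in $\R^5$ \cite{AFL1}. Every bordered Riemann surface is a complete minimal surface bounded by Jordan curves, embedded if $n\ge5$ \cite{ADFL}. In all these results embeddedness comes from general position. In $\R^3$, on the other hand, the unit disc has no complete conformal minimal embedding \cite{CM,MR}.

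This leaves $\R^4$, where transverse double points survive small perturbations. Alarc\'on, Forstneri\v c and L\'opez asked whether every open Riemann surface embeds there as a minimal surface, and whether it does so properly; see \cite{AFL1,AFL2}. Since complex curves are minimal, this is the counterpart for minimal surfaces of the problem of Forster \cite{Fo} and Bell--Narasimhan \cite{BN} on holomorphic embeddings into $\C^2$. The closest result we know of drops conformality: every open Riemann surface has a proper harmonic embedding into $\R^4$ \cite{AL3}, which improves on the dimension $5$ of Greene and Wu \cite{GW}. We prove the following.

\begin{quote}
{\bf Main Theorem.} {\em Every open Riemann surface $M$ admits a complete conformal minimal embedding $X=(X_1,X_2,X_3,X_4):M\to\R^4$.

Moreover, $X$ can be chosen so that the harmonic map $(X_1,X_2,X_3):M\to\R^3$ is an embedding.}
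\end{quote}

We do not obtain properness, and that part of the question remains open. To our knowledge the theorem is new even without completeness. It follows from an approximation result, Theorem \ref{th:main}.

The obstacle in such a construction is that Runge approximation behaves wildly on part of the domain. A deformation of L\'opez--Ros type \cite{LR} confines this behaviour to a thin strip and to two coordinates. We always let $X_4$ be one of them, so in $\R^3$ the strip only moves along parallel lines. If these lines miss the rest of the surface, no double point is created. We therefore carry along the induction a family of such lines through the boundary, which we call a \emph{comb}. The Crossing Lemma shows that an arbitrary disc can be attached along a planar boundary arc, and the comb rebuilt on the new boundary.

Several ingredients are borrowed. The division of a collar into arcs and discs, each deformed in its own direction, follows \cite{AL,AL2}. Exposed points, and the conformal maps of Lemma \ref{lem:expose}, come from the work of Wold and Forstneri\v c \cite{Wo,FW}; such maps were used to keep the conformal structure of complete curves in \cite{AF1}. The labyrinths in Section \ref{sec:complete} are those of Jorge and Xavier \cite{JX}.

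\section{Preliminaries}

\subsection{Riemann surfaces}

We fix $M$ and an auxiliary Riemannian distance $\dist$ on it. A \emph{region} is a compact connected subsurface whose boundary is piecewise smooth and has no cusps. For smoothly bounded regions, $K<L$ means that $K\subset L^\circ$ and that $L\setminus K^\circ$ consists of annuli, each with one boundary curve in $\partial K$ and one in $\partial L$.

The next lemma is a version, allowing corners, of the exposing of boundary points in \cite{FW}.

\begin{lemma}\label{lem:expose}
Let $Q$ be a region and $V\subset\partial Q$ a finite set. Let $\gamma_v:[0,2]\to M$, $v\in V$, be disjoint real-analytic embedded arcs such that $\gamma_v$ leaves $Q$ nontangentially at $\gamma_v(0)=v$ and does not meet $Q$ again. Then there are continuous injective maps $\Phi_n:Q\to M$, locally biholomorphic near $Q\setminus V$, such that:
\begin{enumerate}[\rm (a)]
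\item $\Phi_n\to\mathrm{Id}$ uniformly near each compact subset of $Q\setminus V$;
\item for each neighborhood of $\gamma_v([0,1])$, some fixed neighborhood of $v$ in $Q$ is mapped into it by $\Phi_n$ for all large $n$;
\item there are arcs $\gamma_{v,n}$, converging to $\gamma_v([1,2])$, which meet $\Phi_n(Q)$ only at their initial point $\Phi_n(v)$.
\end{enumerate}
\end{lemma}

\begin{proof}
All points of $V$ are treated at once, so we describe one. Take a holomorphic coordinate $z$ in which $\gamma_v=[0,2]$. For small $r,\theta>0$, the set $Q\cap\{0<|z|<r\}$ lies in the sector $\Sigma=\{0<|z|<r,\ |\arg z|>\theta\}$. Put $\Sigma_n=\Sigma\cup\{z:|z-s|<1/n\text{ for some }s\in[0,1]\}$. Let $\varphi_n:\overline\Sigma\to\overline\Sigma_n$ be the conformal map of Jordan domains that fixes $-r/2$ with positive derivative. By symmetry $\varphi_n(0)=1+1/n$, and by the kernel theorem $\varphi_n\to\mathrm{Id}$ on compact subsets of $\Sigma$. The harmonic measure of $\partial\Sigma_n\setminus\partial\Sigma$ tends to $0$, so Schwarz reflection extends this convergence across the two open straight sides of $\Sigma$. Hence, for large $n$, the map $\varphi_n$ sends $\overline\Sigma\cap\{|z|\le r/8\}$ into the union of $\{|z|\le r/5\}$ and the closed $1/n$-neighborhood of $[0,1]$.

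Set
\[
A=Q\setminus\{|z|<r/4\},\qquad B=(Q\cap\{|z|\le r/2\})\cup\{|z|\le r/5\}\cup[0,2].
\]
The sets $A\setminus B$ and $B\setminus A$ have disjoint closures, and $\varphi_n\to\mathrm{Id}$ on a neighborhood of $A\cap B$. Under these conditions the splitting lemma \cite[Theorem 4.1]{F} gives injective holomorphic maps $a_n,b_n$, converging to the identity on fixed neighborhoods of $A$ and $B$, with $a_n=b_n\circ\varphi_n$ near $A\cap B$. Let $\Phi_n=a_n$ on $A$ and $\Phi_n=b_n\circ\varphi_n$ on $Q\cap B$. For large $n$ this map is injective, since it is injective on each piece and sends $A\setminus B$ and $Q\setminus A$ close to $A\setminus B$ and $B\setminus A$, respectively. Finally take $\gamma_{v,n}=b_n([1+1/n,2])$.
\end{proof}

\subsection{Minimal surfaces in $\R^4$}

For a compact set $K\subset M$, let $\CMI(K)$ be the set of conformal minimal immersions of neighborhoods of $K$ into $\R^4$. We always write
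\[
X=(Y,X_4),\qquad Y=(X_1,X_2,X_3),
\]
and likewise $X'=(Y',X_4')$. Approximation is in the $\mathcal C^1$ sense. We call $X$ \emph{full} if $\partial X_1,\dots,\partial X_4$ are linearly independent over $\C$, which is an open condition.

We need two cases of the Runge--Mergelyan theorem for minimal surfaces.

\begin{lemma}[\cite{AFL1}; {\cite[Chapter 3]{AFL2}}]\label{lem:runge}
\leavevmode
\begin{enumerate}[\rm (a)]
\item If the inclusion of regions $K\subset L$ is a homotopy equivalence, every $X\in\CMI(K)$ can be approximated on $K$ by full elements of $\CMI(L)$.
\item Let $K,T$ be disjoint regions joined by a smooth arc $\gamma$ transverse to their boundaries, and let $X\in\CMI(K\cup T)$. Extend $X$ smoothly along $\gamma$, and extend $dX$ to a smooth field of injective conformal linear maps $T_pM\to\R^4$, $p\in\gamma$, compatible with the derivative of $X|_\gamma$. Then $X$ and this field can be approximated by an element of $\CMI(K\cup\gamma\cup T)$ and its differential.
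\end{enumerate}
\end{lemma}

For $d\in\R^3\setminus\{0\}$, let $\pi_d:\R^3\to d^\perp\cong\C$ be the orthogonal projection. Given $d$, we split $X=(H,F)$ and put
\begin{equation}\label{eq:split}
H=\pi_d Y,\qquad F=\langle Y,d/|d|\rangle+iX_4,\qquad \omega=\partial F,\qquad \eta=\partial\bar F .
\end{equation}
Then $dF=\omega+\bar\eta$, and conformality reads $\omega\eta=-\partial H\,\partial\bar H$. The following approximation with fixed coordinates is of a known type (see \cite{AFeL,AFL2}); we prove the form we use.

\begin{lemma}\label{lem:LR}
Let the inclusion of regions $A\subset N$ be a homotopy equivalence, let $X\in\CMI(N)$ be full, and fix $d$. There is $X'\in\CMI(N)$ with $\pi_dY'=\pi_dY$ which approximates $X$ on $A$ and has whichever of the following properties we choose.
\begin{enumerate}[\rm (a)]
\item It approximates given maps $X^{(k)}\in\CMI(D_k)$ with $\pi_dY^{(k)}=\pi_dY$ on finitely many disjoint closed discs $D_k\subset N\setminus A$.
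\item The pair $(\partial F',\partial\bar F')$ approximates $(g\omega,\eta/g)$ on a given smooth arc $\gamma\subset N$ that meets $A$ only at its initial point. Here $g:\gamma\to\C\setminus\{0\}$ is any continuous function equal to $1$ at that point.
\end{enumerate}
\end{lemma}

\begin{proof}
We work on an open neighborhood $N'$ which deformation retracts onto $N$. For (a), join each $D_k$ to $A$ by an arc $\gamma_k$, with these arcs disjoint and avoiding the zeros of $\omega\eta$. The set $S=A\cup\bigcup_k(\gamma_k\cup D_k)$ is Runge in $N'$. Put $g=1$ on $A$ and $g=\partial F^{(k)}/\omega$ on $D_k$. Extend $g$ continuously and without zeros to the arcs. For a curve $C\subset S$ let
\[
P_C(g)=\int_C g\omega+\overline{\eta/g}.
\]
The differential of $h\mapsto P_C(e^hg)$ at $0$ is $\int_C hg\omega-\overline{h\eta/g}$. If $|g\omega|\ne|\eta/g|$ at a point of $C$, it maps the functions $h$ supported near that point onto $\C$. We arrange for such a point on each $\gamma_k$. Since $\omega/\eta$ is not constant, we can also choose a bouquet of loops in $A^\circ$, forming a homology basis, with such a point on each loop.

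Taking $g$ suitably large on a very short subarc of $\gamma_k$ brings $P_{\gamma_k}(g)$ as close as we like to any given number. A small variation $h$ then makes it equal to that number. We choose the value of $F^{(k)}$ at the end of $\gamma_k$ minus the value of $F$ at its beginning.

Let $g_0$ be a meromorphic function on $N'$ whose divisor is that of $g|_S$. After multiplying $g_0$ by a zero-free holomorphic function with suitable winding numbers, we have $g=g_0e^u$ on $S$. By Mergelyan's theorem we approximate $u$ on $S$, and the above variations $h$ on the union of the curves, by holomorphic functions on $N'$. The implicit function theorem then gives a holomorphic $u'$, close to $u$ on $S$, such that $g'=g_0e^{u'}$ has the same periods $P_C$ as $g$. The forms $g'\omega$ and $\eta/g'$ are holomorphic. Their zeros are those of $\partial F^{(k)},\partial\bar F^{(k)}$ on $D_k$, and those of $\omega,\eta$ elsewhere. Hence $F'=\int g'\omega+\overline{\eta/g'}$ gives the required immersion. Part (b) is proved in the same way, with no period condition on $\gamma$.
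\end{proof}

\subsection{Combs}

\begin{definition}
Let $X\in\CMI(K)$. A point $p\in K$ is \emph{$d$-exposed} (in $K$) if $\pi_dY$ has rank two at $p$ and $\pi_dY(q)\ne\pi_dY(p)$ for all $q\in K\setminus\{p\}$.

If $K$ is a region, a \emph{comb} is a division of $\partial K$ into finitely many compact arcs $\beta_i$, together with \emph{directions} $d_i\in\R^3\setminus\{0\}$, such that:
\begin{enumerate}[\rm (C1)]
\item every point of $\beta_i$ is $d_i$-exposed;
\item there is $c>0$ such that, whenever $d_i$ and $d_j$ are not parallel,
\[
|\det(d_i,d_j,Y(q)-Y(p))|\ge c\,\dist(p,q)\qquad\text{for all }p\in\beta_i,\ q\in\beta_j.
\]
\end{enumerate}
The endpoints of the arcs are the \emph{vertices} of the comb, and the sets $Y(\beta_i)+\R d_i$ are its \emph{walls}. The pair $(K,X)$ is \emph{combed} if $Y|_K$ is an embedding and a comb is given.
\end{definition}

Condition (C2) says that the function $\det(d_i,d_j,Y)$ has disjoint ranges on $\beta_i$ and $\beta_j$, except for its value at a common vertex. At such a vertex its derivatives along both arcs are nonzero.

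\begin{remark}[Stability]\label{rem:stable}
Suppose that a compact set $E\subset K$ consists of $d$-exposed points. The same is then true of a neighborhood of $E$ in a neighborhood of $K$, and it remains true after small changes of $d$ and $X$. Indeed, nearby points are separated by the rank condition and distant points by compactness. This also applies to regions with transverse arcs attached, provided the neighborhoods are chosen after $X$ has been changed. Condition (C2) is stable too. So a combed pair stays combed under $\mathcal C^1$-small changes of the map, the boundary arcs and the directions.
\end{remark}

Parallel walls can be made skew, like the rulings of a hyperboloid.

\begin{lemma}\label{lem:twist}
Let $(K,X)$ be combed, with $\partial K$ smooth.
\begin{enumerate}[\rm (a)]
\item By subdividing the arcs and changing the directions arbitrarily little, we obtain a comb in which no two directions are parallel.
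\item If we also move $\partial K$ arbitrarily little, allowing corners at the vertices, we can arrange in addition that each $\pi_{d_i}Y(\beta_i)$ is a straight segment.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $d$ be a unit vector and $B$ the union of the arcs with direction parallel to $d$. By (C1), $\pi_dY$ embeds $B$. Subdivide $B$ into short arcs $\beta_i$ and choose distinct points $p_i\in\beta_i$. If the subdivision is fine enough, there is $c>0$ with
\begin{equation}\label{eq:monotone}
\langle\pi_d(Y(p_j)-Y(p_i)),\,Y(q)-Y(p)\rangle\ge c\,\dist(p,q),\qquad p\in\beta_i,\ q\in\beta_j,\ i\ne j.
\end{equation}
Indeed, for nearby arcs the projections of both differences point almost along the same tangent direction, and for distant arcs they are almost equal. Fix $o\in\R^3$ and put
\begin{equation}\label{eq:twist}
d_i=d+\delta\,d\times(Y(p_i)-o).
\end{equation}
Then $d_i\times d_j=-\delta\,\pi_d(Y(p_j)-Y(p_i))+O(\delta^2)$. For small $\delta\ne0$ of either sign, \eqref{eq:monotone} gives (C2) for the arcs in $B$. All other conditions persist by stability. Doing this for each direction proves (a).

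For (b), first replace each $\beta_i$ by the nearby arc with the same endpoints which $\pi_dY$ maps onto a segment. These arcs are $\mathcal C^1$-close to the old ones when the subdivision is fine, so we still have a comb and \eqref{eq:monotone} holds. Now apply \eqref{eq:twist} and straighten each arc again, this time with respect to $\pi_{d_i}Y$. This moves it by $O(\delta)$ in $\mathcal C^1$ and fixes its endpoints. Thus \eqref{eq:monotone} holds uniformly as $\delta\to0$, and (C2) follows as before.
\end{proof}

\begin{remark}\label{rem:twin}
The same perturbation repairs the following failure of (C2). Assume (C1), and let $B,B'$ be the unions of the arcs with two nonparallel directions $d,d'$. Suppose that $B$ is smooth and $B\cap B'=\{v_1,v_2\}$. Suppose also that $\det(d,d',Y)$ has the same value at $v_1$ and $v_2$, has nonzero derivative along $\partial K$ at both points, is smaller on the rest of $B$, and is larger on the rest of $B'$. Then (C2) fails on $B\times B'$ only at $(v_1,v_2)$ and $(v_2,v_1)$.

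Use \eqref{eq:twist} with $o=\frac12(Y(v_1)+Y(v_2))$ and with $v_1,v_2$ among the points $p_i$. Write $e=Y(v_2)-Y(v_1)$. At both bad pairs the new determinant equals
\[
-\tfrac{\delta}{2}\,\langle d\times e,\ d'\times e\rangle .
\]
The vectors $d,d',e$ are coplanar, and by (C1) $e$ is parallel to neither $d$ nor $d'$. So this number is positive for one sign of $\delta$. With that sign, the perturbation adds a positive term to a nonnegative one near both bad pairs. Hence (C2) holds within $B$ and between $B$ and $B'$.
\end{remark}

To obtain a homeomorphism in the limit, we must keep new parts of the surface away from old ones. Until Section \ref{sec:theorem} we fix a compact set $Z\subset\R^3$, and \emph{the walls of all combs are required to miss $Z$}. This condition is also stable.

\begin{definition}
An \emph{$\epsilon$-extension} of a combed pair $(K,X)$ is a combed pair $(K',X')$ with
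\[
K\subset K',\qquad \|X'-X\|_{\mathcal C^1(K)}<\epsilon,\qquad Y'(K'\setminus K^\circ)\cap Z=\emptyset.
\]
\end{definition}

A sufficiently fine extension of an $\epsilon$-extension is again an $\epsilon$-extension.

\section{Completeness Lemma}\label{sec:complete}

\begin{lemma}\label{lem:complete}
Let $(K,X)$ be combed, let $K<L$ and $p_0\in K^\circ$, and let $\lambda,\epsilon>0$. Then there is an $\epsilon$-extension $(K',X')$ with $K<K'<L$ in which every path from $p_0$ to $\partial K'$ has $X'$-length at least $\lambda$.
\end{lemma}

Along an arc of the comb we may use a labyrinth. This is impossible at the vertices, so we first send them far away in the coordinate $X_4$.

\subsection{Proof of Lemma \ref{lem:complete}}

Enlarge $K$ slightly, so that it suffices to approximate on a given compact subset of $K^\circ$. By Lemmas \ref{lem:runge} and \ref{lem:twist}, we may assume that $X$ is full and that no two directions are parallel.

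\begin{claim}\label{cl:vertices}
After an extension which adds a thin finger at each vertex, we may assume that $|X_4(v)-X_4(p_0)|>\lambda+1$ for every vertex $v$.
\end{claim}

\begin{proof}
We treat the vertices in turn. Let $d,d'$ be the directions at $v$ and $\ell=\det(d,d',Y-Y(v))$. Let $\gamma^+$ be a short arc of $\{\ell=0\}$ leaving $K$ at $v$. Its points are both $d$-exposed and $d'$-exposed in $K\cup\gamma^+$. We apply Lemma \ref{lem:LR}(b), in the direction $d$, to a much shorter initial subarc $\gamma$.

This deformation does not change $\ell$, so $\pi_{d'}Y(\gamma)$ stays on a line. Orient the line so that the present velocity is positive. The velocity is an affine function of $\Re\xi$, where $\xi=dF(\dot\gamma)$. Replacing $d$ by $-d$ if necessary, it is an increasing one.

Write $a=\omega(\dot\gamma)$, $b=\eta(\dot\gamma)$ and $\xi_0=a+\bar b$. Take a point of $\gamma$ where $ab\neq0$. After an arbitrarily small preliminary change of $g$, we may assume $|a|\ne|b|$ there, say $|a|>|b|$; the other case is symmetric. Near this point, $g\mapsto ga+\overline{b/g}$ maps $\{|g|\ge1\}$ diffeomorphically onto $\{|\xi|\ge|\xi_0|\}$. We can therefore choose $g$ so that $\xi$ first turns from $\xi_0$ to $|\xi_0|$ along a shortest circular arc, and then equals $|\xi_0|+i\kappa$, where $\kappa\ge0$ becomes as large as we please. We let $\gamma$ end there.

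Now $X_4$ is arbitrarily large at the end of $\gamma$, while $\Re\xi_0\le\Re\xi\le|\xi_0|$. So $Y(\gamma)$ stays close to $Y(v)$, and $\pi_{d'}Y(\gamma)$ runs with positive speed inside the old segment $\pi_{d'}Y(\gamma^+)$. Since $d\ell\ne0$, the points of $\gamma$ remain exposed in both directions. The points of $\partial K$ remain exposed as well. Add to $K$ a thin neighborhood of $\gamma$ whose boundary crosses $\{\ell=0\}$ once, transversally, at the tip. Make the tip the new vertex, and give the two sides the directions of the adjacent arcs. By stability this is a comb.
\end{proof}

Let $U$ be a neighborhood of the vertices on which $|X_4-X_4(p_0)|>\lambda+1$. Only paths avoiding $U$ need attention. We treat the arcs $\beta_i$ in turn.

Take a thin rectangle $E\cong[0,1]^2$ in $K$ which meets $\partial K$ exactly in its side $[0,1]\times\{0\}$. We require that this side lie in the interior of $\beta_i$ and contain $\beta_i\setminus U$, and that $([0,\frac18]\cup[\frac78,1])\times[0,1]\subset U$. If $E$ is thin enough, its points are $d_i$-exposed and $Y(E)+\R d_i$ misses $Z$ and the other walls.

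Choose disjoint compact intervals $I_1<\dots<I_n$ in $(0,1)$. Let $D_k=[\frac1{16},\frac23]\times I_k$ for $k$ odd, and $D_k=[\frac13,\frac{15}{16}]\times I_k$ for $k$ even. A path from $p_0$ to $\beta_i$ that avoids $U$ crosses $E$. It either crosses some $D_k$ between its horizontal sides, or has length at least $(n-1)/3$ in the coordinates of $E$. For large $n$, its image under $H=\pi_{d_i}Y$ is longer than $\lambda+1$ in the second case.

On $D_k$ take a holomorphic coordinate $z$, and define $X^{(k)}=(H,F^{(k)})$ by $\partial F^{(k)}=R\,dz$ and $\partial\bar F^{(k)}=-\partial H\,\partial\bar H/(R\,dz)$. For large $R$, crossing $D_k$ costs more than $\lambda+1$. Apply Lemma \ref{lem:LR}(a) with $A=\overline{K\setminus E}$. The new map has the same projection $H$, so it sends $E$ into $Y(E)+\R d_i$, and it is close to $X$ outside $E$. Hence the pair is still combed. The deformations along later arcs can be taken so small on $E\cup U$ that all lengths in question remain at least $\lambda$. \qed

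\section{Crossing Lemma}

This section contains the central step of the construction.

\begin{lemma}\label{lem:cross}
Let $N=K\cup D$ be a region, where $K$ is a region, $D$ is a closed disc, and $K\cap D$ is an arc $\alpha$. Let $X\in\CMI(N)$ be full, and let $(K,X)$ be combed by $(\beta_i,d_i)$, $0\le i\le m$. Assume that:
\begin{enumerate}[\rm (a)]
\item $\alpha$ lies in the interior of $\beta_0$, and the arc $\beta=\overline{(\beta_0\cup\partial D)\setminus\alpha}\subset\partial N$ is smooth and transverse to $\alpha$;
\item $d_0$ is not parallel to any of $d_1,\dots,d_m$;
\item there is an affine function $t$ on $\R^3$, constant in the direction $d_0$, with $t\circ Y=0$ on $\alpha$ and $t\circ Y<0$ on $\beta_0\setminus\alpha$.
\end{enumerate}
Then for every $\epsilon>0$ there is an $\epsilon$-extension $(N,X')$ of $(K,X)$. Its comb contains $(\beta_i,d_i)$ for $1\le i\le m$, and none of its other directions is parallel to one of $d_1,\dots,d_m$.
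\end{lemma}

No assumption is made on the size of $D$ or on the behaviour of $X$ there. We keep the coordinate $t$ and replace the other two coordinates of $Y$, one after the other, across two thin strips near $\alpha$.

\subsection{Proof of Lemma \ref{lem:cross}}

Put $d=d_0$. Choose $d'$ parallel to the plane $\{t=0\}$ and not parallel to any $d_i$, $i\geq 0$. Choose $d''$ transverse to that plane, with $\det(d',d'',d_i)\ne0$ for all $i$. Let $x,y$ be the linear functions with
\[
x(d')=y(d)=1,\qquad x(d)=x(d'')=y(d')=y(d'')=0 .
\]
The projections $\pi_d,\pi_{d'},\pi_{d''}$ are then equivalent to $(t,x)$, $(t,y)$, $(x,y)$, respectively. We use $t,x,y$ also for the coordinates of the map under consideration.

For small $\tau>0$, the level arcs $\{t=s\}$ near $\alpha$, $0\le s\le\tau$, fill a rectangle $C\subset D$. We write $C[s_1,s_2]=C\cap\{s_1\le t\le s_2\}$. By stability we may fix $\tau$ so that:
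\begin{enumerate}[\rm ({A}1)]
\item $Y$ embeds $K\cup C$, and in this set the points of $\beta_0\cup C$ are $d$-exposed and those of $\beta_i$ are $d_i$-exposed;
\item $\det(d,d_i,Y)$ has disjoint ranges on $C$ and $\beta_i$ for $i\ge1$, and $Y(C)+\R d$ misses $Z$.
\end{enumerate}

\begin{claim}\label{cl:u}
There is an injective holomorphic function $u+iu^*$ near $D$ such that:
\begin{enumerate}[\rm ({B}1)]
\item $u<0$ on $\alpha$, and $G=\{p\in D:u(p)\le0\}$ lies in $C[0,\tau/2]$;
\item $u|_{\beta\cap D}$ has exactly two zeros, both simple;
\item $(t,u)$ is an injective immersion on $G$.
\end{enumerate}
\end{claim}

\begin{proof}
The arc $\alpha$ extends analytically beyond its endpoints. Take a Jordan domain containing $D\setminus\alpha$ whose boundary contains this extension, and map it conformally onto the right half-plane so that $\alpha$ has bounded image. By reflection we get an injective holomorphic function $w=u_0+i\sigma$ near $D$, with $u_0=0$ on $\alpha$ and $u_0>0$ on $D\setminus\alpha$. Near $\alpha$, the function $t$ is $u_0$ times a positive smooth function. So its level arcs are graphs over $\sigma$, along which $|du_0/d\sigma|\le c_0u_0$ for some constant $c_0$. Fix $\mu>4c_0$ and set
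\[
u+iu^*=w-\delta e^{i\mu w},\qquad\text{so that}\qquad u=u_0-\delta e^{-\mu\sigma}\cos(\mu u_0).
\]
For small $\delta>0$ this function is injective near $D$ and satisfies (B1) and (B2). On $G$ we have $u_0\le\delta e^{-\mu\sigma}$. Hence, at points of $G$, the derivative along a level arc of $t$ satisfies
\[
\frac{du}{d\sigma}\ \ge\ \tfrac12\,\delta\mu e^{-\mu\sigma}-2c_0u_0\ >\ 0 .
\]
Thus $G$ meets each level arc in an initial interval, possibly empty, on which $u$ has positive derivative. This gives (B3).
\end{proof}

Fix $s>0$ with $C[0,5s]\subset\{u<0\}$. Consider the regions and closed discs
\begin{gather*}
A_1=K\cup C[0,s],\qquad A_2=K\cup C[0,4s],\\
D_1=\overline{D\setminus C[0,2s]},\qquad D_2=\overline{D\setminus C[0,5s]}.
\end{gather*}

\smallskip
\noindent\emph{First deformation.} On $D_1$ keep $t,x$ and replace $y$ by $R_1u+c_1$. Since $\partial u$ has no zeros, the quadratic differential $\sum_{j\le3}(\partial X_j)^2$ of the resulting map has no zeros when $R_1$ is large. It then has a square root on the disc $D_1$, which supplies a fourth coordinate and hence an element of $\CMI(D_1)$. Fix $R_1$, and then take $c_1$ very large. Apply Lemma \ref{lem:LR}(a) to $A_1$ and $D_1$ in the direction $d$.

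The result $X^1$ has the same $(t,x)$ as $X$. By (A1), $Y^1$ embeds $K\cup C$. By (A1) and (A2), the points of $\beta_i$, $i\ge1$, are still $d_i$-exposed in $K\cup C$. If $c_1$ is large and the approximation is close, we also have:
\begin{enumerate}[\rm ({D}1)]
\item the points of $\{y\le c_1\}\cap D_1$ lie in $C$ and are $d'$-exposed in $D_1$;
\item $y<c_1$ on $C[2s,5s]$, and $y-c_1$ has exactly two zeros on $\beta\cap D_1$, both simple;
\item the values of $y$ on $D_1$ exceed its values on $A_1$ and on $Z$;
\item $\det(d',d_i,Y^1)$ has disjoint ranges on $C\cap D_1$ and $\beta_i$ for $i\ge1$.
\end{enumerate}
Items (D1) and (D2) follow from Claim \ref{cl:u} by stability. For (D4), note that $\det(d',d_i,\cdot)$ is a nonconstant affine function of $t$ and $y$. If it involves $y$, it is very large in modulus on $D_1$. Otherwise $d_i$ is parallel to $\{t=0\}$, and then (A2) says that $t$ has disjoint ranges on $C$ and $\beta_i$.

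\smallskip
\noindent\emph{Second deformation.} On $D_2$ keep the coordinates $t,y$ of $X^1$ and replace $x$ by $R_2u^*+c_2$. As before, a fourth coordinate exists for large $R_2$. Fix $R_2$, take $c_2$ very large, and apply Lemma \ref{lem:LR}(a) to $A_2$ and $D_2$ in the direction $d'$.

The result $X'$ is close to $X^1$ on $A_2$ and has the same $(t,y)$ on all of $N$. So (D1)--(D4) hold for $X'$. In addition:
\begin{enumerate}[\rm ({E}1)]
\item $(x,y)$ embeds $D_2$, being close to $(R_2u^*+c_2,R_1u+c_1)$;
\item the values of $x$ on $D_2$ exceed its values on $A_2$ and on $Z$;
\item $\det(d'',d_i,Y')$ has disjoint ranges on $D_2$ and $\beta_i$ for $i\ge1$.
\end{enumerate}
The last item holds because the coefficient of $x$ in $\det(d'',d_i,\cdot)$ is nonzero.

\smallskip
\noindent\emph{The new comb.} Cut $\beta$ at the two endpoints of the level arc $C[3s,3s]$ and at the two zeros in (D2). Let $B$ be the union of the two outer pieces, $B'$ the union of the next two, and $B''$ the middle piece. Give them the directions $d,d',d''$, respectively. By (c) and (D2),
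\begin{equation}\label{eq:ranges}
t\le3s\ \text{ on }B,\qquad t\ge3s\ \text{ and }\ y\le c_1\ \text{ on }B',\qquad y\ge c_1\ \text{ on }B'',
\end{equation}
with equality only at the cutting points. Since
\[
N=A_2\cup C[4s,5s]\cup D_2=A_1\cup C[s,2s]\cup D_1,
\]
we can check exposedness in $N$ piece by piece.
\begin{itemize}
\item The points of $B$ are $d$-exposed in $A_2$ by (A1). They are separated from $C[4s,5s]$ by $t$, and from $D_2$ by $x$.
\item The points of $B'\cup C[4s,5s]$ are $d'$-exposed in $D_1$ by (D1). They are separated from $C[s,2s]$ by $t$, and from $A_1$ by $y$.
\item The points of $B''$ are $d''$-exposed in $D_2$ by (E1). They are separated from $C[4s,5s]$ by $y$, and from $A_2$ by $x$.
\item The points of $\beta_i$, $i\ge1$, are $d_i$-exposed in $A_2$. They are separated from $C[4s,5s]$ by (D4), and from $D_2$ by (E3).
\end{itemize}
This proves (C1). It also shows that $Y'$ embeds $N$: it embeds $A_2$ and $D_2$ with disjoint images, and all remaining points are exposed.

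Condition (C2) holds between $\beta_i$ and $B$ by hypothesis and (A2), between $\beta_i$ and $B'$ by (D4), and between $\beta_i$ and $B''$ by (E3). It holds between $B$ and $B''$ by (E2). By \eqref{eq:ranges}, the two remaining pairs $(B,B')$ and $(B'',B')$ are, up to the signs of the directions, as in Remark \ref{rem:twin}. Applying that remark first to $B$ and then to $B''$ produces a comb. Finally, its walls and $Y'(D)$ miss $Z$ by (A2), (D3) and (E2). \qed

\section{Main Lemma}

\begin{lemma}\label{lem:main}
Let $K\subset L^\circ$ be smoothly bounded regions such that each component of $L\setminus K^\circ$ has exactly one boundary curve in $\partial K$ and at least one in $\partial L$. Let $(K,X)$ be combed, let $L<L^+$, and let $\epsilon>0$. Then there is an $\epsilon$-extension $(N,X')$ with $L<N<L^+$.
\end{lemma}

\subsection{Proof of Lemma \ref{lem:main} when $K<L$}\label{ss:collar}

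We replace $K$ by a polygon, move its vertices out of $L$ by a conformal map, and then cross its sides.

Enlarge $K$ slightly and apply Lemma \ref{lem:twist}(b). This gives a combed pair $(Q,X)$ with $K\subset Q^\circ$ and $Q\subset L^\circ$. Its sides $\alpha_1,\dots,\alpha_m$ have pairwise nonparallel directions $d_i$, and there are at least three sides on each boundary curve. For each $i$ there is a nonconstant affine function $t_i$, constant in the direction $d_i$, with $t_i\circ Y=0$ on $\alpha_i$. We take $t_i\circ Y$ negative on the side of $\alpha_i$ facing $Q$.

\begin{claim}\label{cl:bite}
Let $Q_\rho$ be obtained from $Q$ by removing a coordinate disc of small radius $\rho$ about each vertex. Then $(Q_\rho,X)$ has a comb $(\beta_i,d_i)$ in which $\alpha_i\cap Q_\rho$ lies in the interior of $\beta_i$, and $t_i\circ Y<0$ on the rest of $\beta_i$.
\end{claim}

\begin{proof}
Let $v$ be the common vertex of $\alpha_i$ and $\alpha_j$, and let $\ell=\det(d_i,d_j,Y-Y(v))$. By (C2), the curve $\{\ell=0\}$ is regular at $v$ and transverse to both sides, and $\ell$ has opposite signs on them. The small circle about $v$ meets this curve transversally at two almost antipodal points. So the circular arc in $\partial Q_\rho$ contains exactly one of them. Cut the arc there and add each part to the adjacent side. This gives (C2) for the pair $i,j$, and the other conditions follow by stability. Each part subtends an angle which stays below $\pi$ by a fixed amount as $\rho\to0$. Hence $t_i\circ Y$ is negative on the part added to $\alpha_i$.
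\end{proof}

Choose disjoint analytic arcs $\gamma_v$ from the vertices of $Q$ as in Lemma \ref{lem:expose}. We take them to cross each of $\partial L$ and $\partial L^+$ once, transversally, with $\gamma_v(1)\in(L^+)^\circ\setminus L$. Let $\Phi=\Phi_n$ for a large $n$. The arcs $\gamma_{v,n}$ miss $L$, and they cut the annuli $\overline{L^+\setminus\Phi(Q)}$ into closed discs $\Omega_i$, one along each side $\Phi(\alpha_i)$. The compact set $L\cap\Omega_i$ meets $\partial\Omega_i$ only in the interior of that side.

Take $\rho$ so small that the closure of $\Phi(Q\setminus Q_\rho)$ misses $L$, and put $N_0=\Phi(Q_\rho)$. We can then choose closed discs $D_i\subset\Omega_i$, meeting $\partial\Omega_i$ exactly in $\Phi(\alpha_i\cap Q_\rho)$, such that
\[
N=N_0\cup D_1\cup\dots\cup D_m
\]
has smooth boundary and $L<N<L^+$. The pair $(N_0,X\circ\Phi^{-1})$ inherits the comb of Claim \ref{cl:bite}. For large $n$ it is an $\epsilon$-extension of $(K,X)$.

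We now attach the discs one at a time. Suppose that we have a combed pair on $N_{i-1}=N_0\cup D_1\cup\dots\cup D_{i-1}$ which retains the arcs with indices $k\ge i$, has no other direction parallel to theirs, and is very close to $X\circ\Phi^{-1}$ near those arcs. By Lemma \ref{lem:runge}(a), we may assume that the map is full and defined on $N_i$. Fix beforehand a small $\delta>0$. The level set $\{t_i\circ Y=-\delta\}$ contains an arc $\alpha$ in $N_0$ close to the $i$-th side. Transfer the thin strip between them from $N_{i-1}$ to $D_i$. By stability, the hypotheses of Lemma \ref{lem:cross} hold with $t=t_i+\delta$, and that lemma gives the required pair on $N_i$. After $m$ steps we have an $\epsilon$-extension on $N$. \qed

\subsection{A combed torus}

To add genus we need a model that fits into any handle of $M$, however thin. We identify $\R^2\times\{0\}$ with $\C$ and put $e_3=(0,0,1)$.

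\begin{claim}\label{cl:torus}
Let $a,b\subset M$ be smooth Jordan curves that meet exactly once, transversally. Every neighborhood of $a\cup b$ contains a smoothly bounded one-holed torus $T$ carrying a map $X\in\CMI(T)$ such that $Y$ is an embedding, the points of $\partial T$ are $e_3$-exposed, and $\pi_{e_3}Y(T)$ lies in the closed disc bounded by $\pi_{e_3}Y(\partial T)$.
\end{claim}

\begin{proof}
Let $a_0,b_0$ be the images of the real and imaginary axes in $\C/(\Z+i\Z)$, and let $\Gamma=a_0\cup b_0$. Some neighborhood of $\Gamma$ embeds holomorphically into the given neighborhood of $a\cup b$. To see this, start from a smooth embedding $\iota$ which is holomorphic near $0$, and take a holomorphic immersion $\zeta:M\to\C$ \cite{GN}. Approximate $\zeta\circ\iota$ in $\mathcal C^1$ on the union of $\Gamma$ and a small disc by a holomorphic function, and lift this function through $\zeta$. So it suffices to construct $X$ on arbitrarily thin neighborhoods of $\Gamma$.

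By Mergelyan's theorem with interpolation, there is a holomorphic function $f$ near $\Gamma$ such that $f=z^2+O(z^3)$ at $0$, $df$ has no other zero, $\Re f>0$ on $a_0\setminus\{0\}$, and $\Re f<0$ on $b_0\setminus\{0\}$. Put $y=\Re f$.

Let $\Lambda$ be the cross $\{|\Re z|\le1\}\cup\{|\Im z|\le1\}$, with its corners rounded symmetrically so that the four complementary components are smooth and convex. Let $T_r$ be the image in the torus of $r\Lambda\cap[-\frac12,\frac12]^2$. In the square $[0,1]^2$, the curve $\partial T_r$ is convex and surrounds $z_0=(1+i)/2$. Let $H:T_r\to\C$ be harmonic with boundary values $(z_0-z)/|z_0-z|$. These map $\partial T_r$ diffeomorphically onto the unit circle. By the maximum principle and Hopf's lemma, $|H|<1$ in the interior and $H$ has rank two on $\partial T_r$. Also $H(iz)=iH(z)$, so $\partial\bar H$ vanishes at $0$.

We show that $(H,y)$ embeds $T_r$ for small $r$. If not, then along a sequence $r\to0$ there are points $p_r\ne q_r$ with the same image, or points $p_r=q_r$ where the rank drops. We may assume that they converge. By the sign of $y$, the two limits both lie in $a_0\setminus\{0\}$, both lie in $b_0\setminus\{0\}$, or both equal $0$.

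In the first case use the coordinates $s=\Re z\in(0,1)$ and $\sigma=\Im z/r\in[-1,1]$. The boundary values on $\sigma=\pm1$ have the form $h_1(s)\pm ih_2(s)$, with $h_1'<0$ and $h_2>0$ uniformly in $r$. The function $H-h_1-i\sigma h_2$ is bounded, has bounded Laplacian in $z$, and vanishes on both sides of a strip of width $2r$. On compact ranges of $s$ it is therefore $O(r^2)$, with gradient $O(r)$. So $H$ converges in $\mathcal C^1$, in the coordinates $(s,\sigma)$, to an embedding. This is a contradiction, and the second case is symmetric.

Suppose that $p_r,q_r\to0$. The maps $H(rz)$ converge smoothly on compact subsets of $\Lambda$ to the bounded harmonic map $H_\infty$ with the constant values $(\pm1\pm i)/\sqrt2$ on the four boundary curves. Conformally, $\Lambda$ is a closed disc without four symmetric boundary points, and $H_\infty$ is the horizontal projection of Scherk's graph. So $H_\infty$ maps $\Lambda^\circ$ diffeomorphically onto an open square. Along each boundary curve its normal derivative is nonzero, and $\Re z^2$ has nonzero tangential derivative. Thus the limit $(H_\infty,\Re z^2)$ of $(H(rz),y(rz)/r^2)$ embeds $\Lambda$. It follows that $p_r/r$ and $q_r/r$ cannot both stay bounded.

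Passing to a subsequence, $|y(p_r)|/r^2\to\infty$, and so both quotients tend to infinity. The sign of $y$ puts the two points along the same axis, say the real one. On the rectangles $\{Rr\le\pm\Re z\le1/R,\ |\Im z|\le r\}$ with $R$ large, rescaling by $r$ shows that $\Re H$ is close to $\pm1/\sqrt2$ and that $r\nabla\Im H$ is close to $(0,1/\sqrt2)$. So both points lie in the same rectangle. There the differential of $(\sqrt y,\,r\Im H)$ is close to a constant invertible matrix, so this map is an injective immersion. This is again a contradiction.

Fix a small $r$. Take holomorphic $1$-forms $\theta_1,\theta_2$ near $T_r$ which vanish at $0$ and have periods dual to $a_0,b_0$. For small $c\in\C^2$ and $\delta>0$, put
\[
\omega=df+c_1\theta_1+c_2\theta_2,\qquad \eta=-\delta^2\,\partial H\,\partial\bar H/\omega .
\]
The only zero of $\omega$ is a simple one at $0$, so $\eta$ is holomorphic. By the implicit function theorem there is $c=O(\delta^2)$ for which $\omega+\bar\eta$ has no periods. Write $\omega+\bar\eta=dF$, with $F=f+O(\delta^2)$ in $\mathcal C^1$. Then $X=(\delta H,F)$ is conformal and harmonic, and $Y=(\delta H,\Re F)$ is an embedding for small $\delta$. Shrinking $T_r$ slightly gives $T$.
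\end{proof}

A thin annulus $T$ about an analytic Jordan curve has a simpler model. Map it conformally onto a round annulus in $\C\times\{0\}$, with a chosen boundary curve going to the outer circle. All its points are then $e_3$-exposed.

\subsection{Proof of Lemma \ref{lem:main} in general}

We use induction on $-\chi(L\setminus K^\circ)$. If this number is zero, \S\ref{ss:collar} applies. Otherwise some component of $L\setminus K^\circ$ has positive genus, or has at least two boundary curves in $\partial L$. In its interior choose a torus $T$ as in Claim \ref{cl:torus} in the first case, and an annulus $T$ parallel to one of those curves in the second. Join $T$ to $K$ by a transverse arc $\gamma$ in that component, starting at an interior point $p$ of a comb arc with direction $d$. For the annulus, let the outer circle correspond to the curve where $\gamma$ ends.

Take a small closed disc $\Delta$ about $p$ whose points are $d$-exposed in $K\cup\Delta$, and such that $Y(\Delta)+\R d$ misses $Z$ and the other walls. Define $X$ on $T$ as the model composed with a similarity that preserves the splitting $\R^3\times\R$ and takes the direction $e_3$ to $d$. We choose it so that $\pi_dY(T)$ lies in a small disc inside $\pi_dY(\Delta^\circ\setminus K)$. Using a reflection if needed, the Jacobian of $\pi_dY$ has the same sign at both ends of $\gamma$.

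Extend $\pi_dY$ along $\gamma$ as an embedded arc in $\pi_dY(\Delta^\circ)$ that meets $\pi_dY(K\cup T)$ only at its ends. The planes in $\R^4$ that project isomorphically onto $d^\perp$ form an affine space. So the tangent planes at the ends of $\gamma$ can be joined by a path of such planes. Lift the velocity of the projected arc to these planes. This determines a field of conformal linear maps along $\gamma$ and, by integration, an extension of $X$. We translate $X|_T$ along $d$ and the fourth axis to match the endpoint.

Now $Y$ embeds $K\cup\gamma\cup T$. The points of $\gamma\cup\partial T$ are $d$-exposed, and the points of $\partial K$ remain exposed in their directions. Apply Lemma \ref{lem:runge}(b), and let $K'$ be a thin smooth neighborhood of $K\cup\gamma\cup T$. Give the new part of the boundary the direction $d$. By stability we obtain an arbitrarily fine extension on $K'$. The regions $K'\subset L$ satisfy the hypothesis of the lemma with a smaller value of $-\chi$, which completes the induction. \qed

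\section{Main Theorem}\label{sec:theorem}

A smoothly bounded region $K$ is \emph{canonical} if each component of $M\setminus K$ has noncompact closure and connected frontier. Every compact subset of $M$ lies in the interior of a canonical region \cite{AS}.

\begin{theorem}\label{th:main}
Let $K\subset M$ be a canonical region and let $(K,X)$ be combed. Then $X$ can be approximated on $K$ by complete conformal minimal immersions $\widehat X=(\widehat Y,\widehat X_4):M\to\R^4$ such that $\widehat Y:M\to\R^3$ is an embedding.
\end{theorem}

The Main Theorem is the case where $K$ is a closed coordinate disc, $X(z)=(z,0)\in\C\times\C$, and all directions equal $e_3$.

\subsection{Proof of Theorem \ref{th:main}}

Exhaust $M$ by canonical regions $K=L_0,L_1,L_2,\dots$, each in the interior of the next, and fix $p_0\in K^\circ$. Put $(K_0,X^0)=(K,X)$ and $Z_0=\emptyset$. We construct combed pairs $(K_j,X^j)$ and compact sets $Z_j\subset\R^3$, missed by the walls of $(K_j,X^j)$, such that for $j\ge1$:
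\begin{enumerate}[\rm (1$_j$)]
\item $L_j<K_j\subset L_{j+1}^\circ$;
\item $\|X^j-X^{j-1}\|_{\mathcal C^1(K_{j-1})}<\epsilon_j$;
\item the $X^j$-distance from $p_0$ to $\partial K_j$ is greater than $j$;
\item $Y^j(K_j\setminus K_{j-1}^\circ)\cap Z_{j-1}=\emptyset$;
\item $Z_{j-1}\cup Y^j(K_{j-1})\subset Z_j^\circ$.
\end{enumerate}
Given stage $j-1$ and any $\epsilon_j>0$, apply Lemma \ref{lem:main} and then Lemma \ref{lem:complete}, both with $Z=Z_{j-1}$. This gives (1$_j$)--(4$_j$). The new walls form a closed set which misses $Z_{j-1}$, and which misses $Y^j(K_{j-1})$ by (C1). So we can choose $Z_j$ as in (5$_j$).

Conditions (3$_j$)--(5$_j$), and the fact that $Y^j$ embeds $K_j$, are open in $\mathcal C^1(K_j)$. We take each $\epsilon_j$ so small that, for every $j$, they also hold for the limit $\widehat X=\lim X^j$. The limit is harmonic and conformal, and is as close to $X$ on $K$ as we wish. The map $\widehat Y$ is an injective immersion, and $\widehat X$ is complete by (3$_j$).

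It remains to show that $\widehat Y$ has a continuous inverse. Suppose $\widehat Y(q_n)\to\widehat Y(p)$, with $p\in K_{j-1}$. By (5$_j$), $\widehat Y(q_n)\in Z_j$ for large $n$. The sets $Z_k$ increase, so the conditions (4$_k$) for $k>j$ give $\widehat Y(M\setminus K_j)\cap Z_j=\emptyset$. Hence $q_n$ lies in the compact set $K_j$ for large $n$, and injectivity forces $q_n\to p$. Thus $\widehat Y$ is an embedding, and so is $\widehat X$. \qed

\subsection{Embedding dimensions}

\begin{corollary}
\leavevmode
\begin{enumerate}[\rm (i)]
\item The least $n$ such that every open Riemann surface has a complete conformal minimal embedding into $\R^n$ is $4$.
\item The least $n$ such that every open Riemann surface has a harmonic embedding into $\R^n$ is $3$.
\end{enumerate}
\end{corollary}

\begin{proof}
The upper bounds are the Main Theorem. A complete embedded simply connected minimal surface in $\R^3$ is proper \cite{CM}, hence a plane or a helicoid \cite{MR}. It is therefore conformally $\C$, which excludes the unit disc. A surface of positive genus does not embed in $\R^2$.
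\end{proof}

\begin{thebibliography}{ADFL}

\bibitem[AS]{AS} L. V. Ahlfors and L. Sario, \emph{Riemann surfaces}, Princeton University Press, 1960.

\bibitem[ADFL]{ADFL} A. Alarc\'on, B. Drinovec Drnov\v sek, F. Forstneri\v c and F. J. L\'opez, \emph{Every bordered Riemann surface is a complete conformal minimal surface bounded by Jordan curves}, Proc. London Math. Soc. 111 (2015).

\bibitem[AFeL]{AFeL} A. Alarc\'on, I. Fern\'andez and F. J. L\'opez, \emph{Harmonic mappings and conformal minimal immersions of Riemann surfaces into $\R^N$}, Calc. Var. Partial Differential Equations 47 (2013).

\bibitem[AF1]{AF1} A. Alarc\'on and F. Forstneri\v c, \emph{Every bordered Riemann surface is a complete proper curve in a ball}, Math. Ann. 357 (2013).

\bibitem[AF2]{AF2} A. Alarc\'on and F. Forstneri\v c, \emph{Null curves and directed immersions of open Riemann surfaces}, Invent. Math. 196 (2014).

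\bibitem[AFL1]{AFL1} A. Alarc\'on, F. Forstneri\v c and F. J. L\'opez, \emph{Embedded minimal surfaces in $\R^n$}, Math. Z. 283 (2016).

\bibitem[AFL2]{AFL2} A. Alarc\'on, F. Forstneri\v c and F. J. L\'opez, \emph{Minimal surfaces from a complex analytic viewpoint}, Springer, 2021.

\bibitem[AL1]{AL} A. Alarc\'on and F. J. L\'opez, \emph{Compact complete null curves in complex 3-space}, Israel J. Math. 195 (2013); arXiv:1106.0684.

\bibitem[AL2]{AL2} A. Alarc\'on and F. J. L\'opez, \emph{Minimal surfaces in $\R^3$ properly projecting into $\R^2$}, J. Differential Geom. 90 (2012).

\bibitem[AL3]{AL3} A. Alarc\'on and F. J. L\'opez, \emph{Proper harmonic embeddings of open Riemann surfaces into $\R^4$}, arXiv preprint, 2022.

\bibitem[BN]{BN} S. R. Bell and R. Narasimhan, \emph{Proper holomorphic mappings of complex spaces}, in Several complex variables VI, Springer, 1990.

\bibitem[CM]{CM} T. H. Colding and W. P. Minicozzi II, \emph{The Calabi--Yau conjectures for embedded surfaces}, Ann. of Math. 167 (2008).

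\bibitem[Fo]{Fo} O. Forster, \emph{Plongements des vari\'et\'es de Stein}, Comment. Math. Helv. 45 (1970).

\bibitem[F]{F} F. Forstneri\v c, \emph{Noncritical holomorphic functions on Stein manifolds}, Acta Math. 191 (2003).

\bibitem[FW]{FW} F. Forstneri\v c and E. F. Wold, \emph{Bordered Riemann surfaces in $\C^2$}, J. Math. Pures Appl. 91 (2009).

\bibitem[GW]{GW} R. E. Greene and H. Wu, \emph{Embedding of open Riemannian manifolds by harmonic functions}, Ann. Inst. Fourier 25 (1975).

\bibitem[GN]{GN} R. C. Gunning and R. Narasimhan, \emph{Immersion of open Riemann surfaces}, Math. Ann. 174 (1967).

\bibitem[JX]{JX} L. P. Jorge and F. Xavier, \emph{A complete minimal surface in $\R^3$ between two parallel planes}, Ann. of Math. 112 (1980).

\bibitem[LR]{LR} F. J. L\'opez and A. Ros, \emph{On embedded complete minimal surfaces of genus zero}, J. Differential Geom. 33 (1991).

\bibitem[MR]{MR} W. H. Meeks III and H. Rosenberg, \emph{The uniqueness of the helicoid}, Ann. of Math. 161 (2005).

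\bibitem[Wo]{Wo} E. F. Wold, \emph{Embedding Riemann surfaces properly into $\C^2$}, Internat. J. Math. 17 (2006).

\end{thebibliography}

\end{document}
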